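# Computing all mod 2 Betti numbers of a semi-algebraic set in singly exponential time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that computes all mod 2 Betti numbers of an arbitrary semi-algebraic set defined over $\mathbb Z$, in time singly exponential in the number of variables. The best previous worst-case bound was doubly exponential. We also show that the problem is complete for polynomial space, and that connected components can be counted with an exponent linear in the number of variables. The algorithm uses homological perturbation from a diagonal polynomial to compute complex periods, and recovers the real topology from their behaviour under complex conjugation.

## 1. Introduction

Let $S\subset\mathbb R^n$ be defined by a Boolean formula of length $L$ in sign conditions on $s$ integer polynomials. Let their degrees be at most $d$ and their coefficient bit sizes at most $\tau$, with $d,\tau\ge2$.

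The Betti numbers of $S$ are at most singly exponential in $n$. Whether they can be computed in singly exponential time is a central open problem of algorithmic real algebraic geometry [B08, §9]. Whether they can be computed in polynomial space was left open in [BC].

### Previous results

- **All Betti numbers.** The best worst-case bound, for any coefficient field, is $(sd)^{2^{O(n)}}$, by triangulation [BPR]. See [BB] for a recent account. The numerical algorithms of [BCL, BCT] are singly exponential only outside a set of ill-conditioned inputs.
- **The numbers $b_0,\dots,b_\ell$.** Basu [B06] and Basu–Karisani [BK] obtain $(sd)^{n^{O(\ell)}}$.
- **Connected components.** The general bound is $s^{n+1}d^{O(n^2)}$ [BPR, Ch. 16]. For algebraic sets, Basu–Roy [BR] obtain $(n^{\log n}d)^{O(n\log^2n)}$. For smooth bounded algebraic sets, Safey El Din–Schost [SS] obtain $(nd)^{O(n\log n)}$ with a randomized algorithm.
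- **Space.** Computing $b_0$ is FPSPACE-complete, by work of Canny and Reif. For higher Betti numbers only hardness was known [BC].

The bounds above count arithmetic operations.

### New results

From now on, $b_k(S)=\dim H_k(S;\mathbb F_2)$ and $b(S)=\sum_kb_k(S)$. Our algorithms are deterministic, and time means bit operations. We assume no smoothness, compactness or genericity.

**Theorem 1.** If $S$ is defined by a conjunction of $s$ equations and strict or weak inequalities, then all $b_k(S)$ can be computed in time $\tau^{O(1)}(sd)^{O(n)}$. They can also be computed in work space $(n\log(sd)+\log\tau)^{O(1)}$.

**Theorem 2.** For arbitrary $S$ and any $\ell\ge0$, the numbers $b_0(S),\dots,b_\ell(S)$ can be computed in time
$$(L\tau)^{O(1)}\big((\ell+1)sd\big)^{O((\ell+1)n)}.$$
In particular:

- all mod 2 Betti numbers can be computed in time $(L\tau)^{O(1)}(nsd)^{O(n^2)}$;
- the connected components can be counted in time $(L\tau)^{O(1)}(sd)^{O(n)}$.

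**Theorem 3.** All mod 2 Betti numbers of an arbitrary $S$ can be computed in polynomial space. For each fixed $k$, computing $b_k(S)$ is FPSPACE-complete under Turing reductions.

This answers both questions for coefficients in $\mathbb F_2$, in the Turing model. The method does not give rational Betti numbers in general. It does give them when $H_*(S;\mathbb Z)$ has no 2-torsion, and $b_0$ is independent of the coefficients. We do not treat the arithmetic model over an arbitrary real closed field.

### Method and credits

We start from an idea of Johnson-Freyd [JF]. He treats a polynomial as a perturbation of a diagonal one, $\sum x_i^D$, whose Koszul complex has homology in one degree and an explicit contracting homotopy. The homological perturbation lemma then reduces all the associated integrals to $(D-1)^n$ monomial integrals. All critical points contribute, including the non-real ones.

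We apply this reduction to chains with boundary on a level set $\{F=t\}$ in $\mathbb C^n$. It gives a differential equation of singly exponential size. Solving that equation gives the integer matrix of complex conjugation on homology. Since this homology lies in one degree, Smith theory gives the exact total Betti number of the real set $\{F\le t\}$. The jumps of that number as $t$ varies, together with the Morse indices, determine the individual Betti numbers. The main analytic step is a bound on the precision required (§6).

Several ingredients have precedents.

- The Smith equality is classical [Br].
- The jump rule is that of Delfinado–Edelsbrunner [DE].
- Similar Picard–Fuchs systems appear in [BNY].
- Sertöz [Se] computes periods by deformation from a Fermat hypersurface; see also [LPV].
- Deligne [De] used the Schwarz lemma for Hodge structures to bound monodromy.

## 2. Conventions

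Fix a size parameter $W$. A quantity is **moderate** if its absolute value, or its operator norm, is at most $2^{W^{O(1)}}$. The constants in such bounds are absolute, so they can be built into the algorithm.

A computation is **fast** if it is performed by uniform Boolean circuits of size $W^{O(1)}$ and depth $(\log W)^{O(1)}$. It can then be done in time $W^{O(1)}$, and also in space $(\log W)^{O(1)}$ [Bo]. We may compose a bounded number of fast computations, or run $W^{O(1)}$ of them in parallel.

On inputs of length $W^{O(1)}$ the following operations are fast:

- arithmetic, sorting, and iterated sums and products of matrices or univariate polynomials;
- determinants, inverses and characteristic polynomials [BCP];
- rank over $\mathbb F_2$ [Mu];
- approximating all complex roots of an integer polynomial to $W^{O(1)}$ bits [Ne].

Fractions need not be reduced. We also use the classical root bounds. For an integer polynomial of degree and bit size $W^{O(1)}$, the nonzero roots, the differences of distinct roots, and the inverses of these numbers are all moderate.

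In §§3–7, let $n\ge2$, let $D\ge4$ be even, and put
$$F=F_0+g,\qquad F_0=x_1^D+\dots+x_n^D,\qquad g\in\mathbb Z[x],\quad \deg g<D.$$
We assume that $D^n$ and the bit size of $g$ are $W^{O(1)}$. Write
$$\mathcal B=\{0,\dots,D-2\}^n,\qquad \mu=|\mathcal B|=(D-1)^n,$$
$$X_t=\{x\in\mathbb C^n:F(x)=t\},\qquad M_c=\{x\in\mathbb R^n:F(x)\le c\}.$$
The sets $M_c$ are compact.

Let $\Sigma\subset\mathbb C$ be the set of critical values. By Bézout's theorem, $F$ has $\mu$ critical points counted with multiplicity. Call $F$ **generic** if $|\Sigma|=\mu$. In that case all critical points are nondegenerate, and a critical point is real exactly when its value is real.

## 3. Real Betti numbers from complex conjugation

Let $\zeta=e^{2\pi i/D}$, and let $\gamma_j$ multiply $x_j$ by $\zeta$. Put
$$\Delta=\{x\in\mathbb R_{\ge0}^n:F_0(x)\le1\},\qquad \Delta_k=\prod_{j=1}^n\gamma_j^{k_j}(1-\gamma_j)\,\Delta\quad(k\in\mathcal B).$$
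We use two facts due to Pham [Ph]; see also [Lo].

- The groups $H_q(\mathbb C^n,\{F_0=1\};\mathbb Z)$ vanish for $q\ne n$, and the $\Delta_k$ form a basis for $q=n$.
- The translates of $\partial\Delta_0$ under the group generated by the $\gamma_j$ have pairwise intersection numbers of absolute value at most 2.

For $t\notin\Sigma$, the closure $Y_t\subset\mathbb P^n$ of $X_t$ is smooth and transverse to the hyperplane at infinity. This also holds for complex $g$, and the set of such pairs $(g,t)$ is connected. By Ehresmann's theorem, $H_*(\mathbb C^n,X_t;\mathbb Z)$ is therefore concentrated in degree $n$, where it forms a local system of free groups of rank $\mu$.

For real $c\notin\Sigma$, let $\sigma_c$ be the action of complex conjugation on $H_n(\mathbb C^n,X_c;\mathbb Z)$.

**Proposition 3.1.** If $M_c\neq\emptyset$, then
$$b(M_c)=\frac{\mu+1}{2}-\operatorname{rank}_{\mathbb F_2}(1+\sigma_c).$$

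*Proof.* Consider the Borel equivariant cohomology of $(\mathbb C^n,X_c)$ for the conjugation action of $\mathbb Z/2$, with coefficients in $\mathbb F_2$. Its Serre spectral sequence has only one nonzero row. So in every large degree its dimension is
$$\dim\big(\ker(1+\sigma_c)/\operatorname{im}(1+\sigma_c)\big)=\mu-2\operatorname{rank}_{\mathbb F_2}(1+\sigma_c).$$
In large degrees it also equals the equivariant cohomology of the fixed pair $(\mathbb R^n,\partial M_c)$ [Br, Ch. VII]. The displayed number is thus $\dim H_*(\mathbb R^n,\partial M_c)$.

By excision,
$$H_*(\mathbb R^n,\partial M_c)\cong H_*(M_c,\partial M_c)\oplus H_*(\mathbb R^n,M_c).$$
The first summand has dimension $b(M_c)$ by Lefschetz duality. The second has dimension $b(M_c)-1$. ∎

Suppose $F$ is generic. For a real critical point $p$, let $\varepsilon(p)$ be the jump of $b(M_c)$ as $c$ increases through $F(p)$.

**Lemma 3.2.** Let $U\subset\mathbb R^n$ be bounded and open, with $F>c^*$ on $\partial U$. Suppose $c^*$ is a regular value of $F|_U$. Let $\mathcal P$ be the set of critical points in $U\cap M_{c^*}$. Then
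$$\begin{aligned}b_k(U\cap M_{c^*})={}&\#\{p\in\mathcal P:\operatorname{ind}p=k,\ \varepsilon(p)=1\}\\&-\#\{p\in\mathcal P:\operatorname{ind}p=k+1,\ \varepsilon(p)=-1\}.\end{aligned}$$

*Proof.* For $c\le c^*$, the set $U\cap M_c$ is open and closed in $M_c$. Passing a critical point $p$ of index $j$ attaches a $j$-cell to the part containing $p$ and leaves the other part unchanged. Either $b_j$ of that part increases by one, or its $b_{j-1}$ decreases by one. These are the cases $\varepsilon(p)=1$ and $\varepsilon(p)=-1$. ∎

## 4. Perturbation from the diagonal polynomial

Consider two maps from polynomial vector fields to polynomials:
$$\partial^{\rm cl}v=v(F),\qquad \partial^{\rm rel}v=\operatorname{div}\big((F-t)v\big).$$
The first is the classical differential of [JF]. The second replaces the quantum differential of [JF], because we integrate over chains bounded by $X_t$. We work over $\mathbb Q$ in the first case and over $\mathbb Q[t]$ in the second. Degrees refer to $x$.

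**Lemma 4.1.** Let $\partial$ be either map. Let $p\in\mathbb Q[x]$ have degree at most $2nD$ and bit size $W^{O(1)}$. There is a fast computation of a decomposition
$$p=\sum_{\beta\in\mathcal B}a_\beta x^\beta+\partial v,\qquad \deg v\le\deg p-D+1.$$
The $a_\beta$ depend polynomially on the coefficients of $p$ and $g$.

*Proof.* Write $\partial=\partial_0+\partial_1$, where $\partial_0$ is obtained by setting $g=0$ and $t=0$. Let $\pi$ fix the monomials $x^\alpha$ with $\alpha\in\mathcal B$ and kill the others.

Define a homotopy $h$ as follows. Put $h(x^\alpha)=0$ for $\alpha\in\mathcal B$. Otherwise take the least $j$ with $\alpha_j\ge D-1$, and put
$$v_\alpha=\frac{x^\alpha}{Dx_j^{D-1}}\frac{\partial}{\partial x_j},\qquad h^{\rm cl}(x^\alpha)=v_\alpha,\qquad h^{\rm rel}(x^\alpha)=v_\alpha-\frac{\operatorname{div}v_\alpha}{n+|\alpha|}\,\mathcal E,$$
where $\mathcal E=\sum x_i\,\partial/\partial x_i$. For homogeneous $q$ we have $\operatorname{div}(q\mathcal E)=(n+\deg q)q$. Hence $\partial_0h=1-\pi$ in both cases.

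The operator $\partial_1h$ strictly lowers degree. So
$$q=\sum_{j=0}^{2nD}(-\partial_1h)^jp$$
satisfies $p=q+\partial_1hq=\pi q+\partial(hq)$. This is the required decomposition. It uses only sums and powers of matrices of size $\binom{2nD+n}{n}=D^{O(n)}$. ∎

The monomials indexed by $\mathcal B$ therefore span the $\mu$-dimensional Jacobian ring, so they form a basis. For $\deg Q\le nD$, define the multiplication matrix $A_Q$ by
$$Qx^\alpha\equiv\sum_\beta(A_Q)_{\alpha\beta}x^\beta.$$
Its eigenvalues are the values of $Q$ at the critical points. Put $A=A_F$ and $\chi(t)=\det(t-A)$.

**Lemma 4.2.** Let $l(x)=-D\sum_j2^{j(D-1)}x_j$. There is an integer $m$ with $0\le m\le2\mu^2$ such that $F+ml$ is generic. Finding it is fast.

*Proof.* The critical values of $F_0+l$ are
$$(1-D)\sum_j2^{jD}\xi_j,\qquad \xi_j^{D-1}=1.$$
Distinct $(D-1)$-th roots of unity differ by at least $4/(D-1)>2/(2^D-1)$. Considering the largest index at which two tuples differ shows that these values are distinct.

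Substitute $x=m^{1/(D-1)}y$ in $F+ml$ and divide by $m^{D/(D-1)}$. The result tends to $F_0+l$ as $m\to\infty$. So $F+ml$ is generic for large $m$, and its critical values are $O(m^{D/(D-1)})$.

The discriminant of its characteristic polynomial is thus a nonzero polynomial in $m$ of degree less than $2\mu^2$. Test all candidates in parallel. ∎

**Lemma 4.3.** For generic $F$, one can determine fast the real critical points, to $W^{O(1)}$ bits, and their Morse indices. One can also determine fast the sign at each of them of any $Q\in\mathbb Q[x]$ of degree at most $nD$ and bit size $W^{O(1)}$.

*Proof.* Approximate the roots $c_j$ of $\chi$. Root separation decides which are real. The matrices $A_Q$ are simultaneously diagonalizable, so the critical point $p_j$ over $c_j$ satisfies
$$Q(p_j)=\operatorname{tr}\big(A_Q\operatorname{adj}(c_j-A)\big)/\chi'(c_j).$$
This gives $Q(p_j)$ to $W^{O(1)}$ bits. If it is nonzero, its inverse is moderate, because it is an eigenvalue of $A_Q$. So its sign can be decided.

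Taking $Q=\det\operatorname{Hess}F$ shows that the Hessian at $p_j$ has moderate inverse. Its index therefore equals that of a rational symmetric approximation with $W^{O(1)}$ bits. Descartes' rule of signs reads this index from the characteristic polynomial. ∎

## 5. Periods

Assume through §7 that $F$ is generic, and write $dx=dx_1\wedge\dots\wedge dx_n$. For a flat basis $\Delta_k(t)$ of $H_n(\mathbb C^n,X_t;\mathbb Z)$, define
$$\Pi(t)=\Big(\int_{\Delta_k(t)}x^\alpha dx\Big)_{\alpha,k\in\mathcal B}.$$
The forms have real coefficients. So for real $c\notin\Sigma$,
$$\overline{\Pi(c)}=\Pi(c)\,\sigma_c.\tag{1}$$

**Lemma 5.1.** There is a fast computation of a matrix $B(t)$ over $\mathbb Q[t]$ such that
$$(t-A)\Pi'(t)=B(t)\Pi(t).\tag{2}$$

*Proof.* Put $I_p(t)=\int_{\Delta_k(t)}p\,dx$. The Gelfand–Leray formula says that $I_p'(t)=\int_{\partial\Delta_k(t)}p\,dx/dF$. Together with Stokes' theorem, it gives
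$$I'_{Fp}=tI'_p,\qquad I'_{v(F)}=I_{\operatorname{div}v},\qquad \int_{\Delta_k(t)}(\partial^{\rm rel}v)\,dx=0.$$
Apply Lemma 4.1 twice to write
$$Fx^\alpha=\sum_\beta A_{\alpha\beta}x^\beta+v(F),\qquad \operatorname{div}v=\sum_\beta B_{\alpha\beta}(t)x^\beta+\partial^{\rm rel}w.$$
The three identities now give (2). ∎

Let $\Pi_0$ be the period matrix for $g=0$ and $t=1$ in Pham's basis. With $a_j=(\alpha_j+1)/D$, Dirichlet's integral gives
$$(\Pi_0)_{\alpha k}=\frac{\prod_j\Gamma(a_j)}{D^n\,\Gamma(1+\sum_ja_j)}\prod_j\zeta^{k_j(\alpha_j+1)}\big(1-\zeta^{\alpha_j+1}\big).\tag{3}$$
This is a diagonal matrix times a tensor power of the Vandermonde matrix on $\zeta,\dots,\zeta^{D-1}$. Thus $\Pi_0$ and $\Pi_0^{-1}$ are moderate.

**Lemma 5.2.** There is $z_0\in(0,\frac12)$, with $1/z_0$ moderate, such that the following holds for $0<|z|\le2z_0$. The value $t=z^{-D}$ is regular, and in a suitable flat basis
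$$\Pi(t)=\operatorname{diag}(z^{-|\alpha|-n})\,\widehat\Pi(z).$$
The matrices $\widehat\Pi(z)$, $\widehat\Pi(z)^{-1}$ and $(\widehat\Pi(z)-\Pi_0)/z$ are uniformly moderate.

*Proof.* The critical values are moderate, so $t$ is regular for suitable $z_0$. The substitution $x=y/z$ identifies $X_t$ with $\{F_0+g_z=1\}$, where $g_z(y)=z^Dg(y/z)$. Writing $\|\cdot\|_1$ for the sum of the absolute values of the coefficients, we have $\|g_z\|_1\le|z|\|g\|_1$.

On Pham's cycles $\partial\Delta_k$ we have $F_0(y)=1$ and $|y_j|\le1$. On the circle $|r-1|=1/(2D)$,
$$|r^D-1|>\tfrac13,\qquad |g_z(ry)|\le2|z|\|g\|_1.$$
For $|z|\le1/(6\|g\|_1+1)$, Rouché's theorem gives a unique root $r(y,z)$ of $r^D+g_z(ry)=1$ inside this circle. It is holomorphic in $z$, and $r(y,0)=1$.

The map $y\mapsto r(y,z)y$ transports Pham's cycles to $\{F_0+g_z=1\}$. The cones over the transported cycles form a flat basis. By Stokes' theorem their periods are
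$$\widehat\Pi_{\alpha k}(z)=\frac1{|\alpha|+n}\int_{\partial\Delta_k}r(y,z)^{|\alpha|+n}\,y^\alpha\,\iota_{\mathcal E}dy.$$
These functions are holomorphic and bounded by $4^n$, and $\widehat\Pi(0)=\Pi_0$. Cauchy's estimate bounds $(\widehat\Pi(z)-\Pi_0)/z$. Shrinking $z_0$ by a moderate factor then bounds $\widehat\Pi^{-1}$. ∎

We use this basis and its analytic continuations from now on. Put $R=z_0^{-D}$. Then $R$ is moderate and $\Sigma\subset\{|t|<R/2\}$.

**Lemma 5.3.** As $t\to c_j\in\Sigma$ in a sector, $\Pi(t)=O(|t-c_j|^{-n/2})$. Moreover,
$$(\det\Pi(t))^2=(\det\Pi_0)^2\chi(t)^n.\tag{4}$$

*Proof.* Since $c_j$ is a simple eigenvalue of $A$, the matrix $(t-A)^{-1}B(t)$ has at most a simple pole there, with residue of rank at most one.

In Morse coordinates $F=c_j+\sum y_i^2$, multiply the real unit ball by $\sqrt{t-c_j}$. This is a relative cycle. Its period vector is $(t-c_j)^{n/2}f(t)$ with $f$ holomorphic, and the entry $\alpha=0$ of $f(c_j)$ is nonzero. So the residue has eigenvalue $n/2$. It is therefore diagonalizable, with eigenvalues $n/2,0,\dots,0$. Gronwall's inequality in an eigenbasis gives the first claim.

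By Liouville's formula, $(\det\Pi)^2/\chi^n$ has polynomial logarithmic derivative, so it is entire. Since $\sum_{\alpha\in\mathcal B}(|\alpha|+n)=nD\mu/2$, Lemma 5.2 shows that it tends to $(\det\Pi_0)^2$ at infinity. Hence it is constant. ∎

## 6. A growth bound

The coefficients of (2) can be as large as $2^{W^{O(1)}}$. A direct use of Gronwall's inequality would exponentiate this bound once more, and the algorithm would need too many digits. Hodge theory avoids this loss.

Let $V_t=H^{n-1}_{\rm prim}(Y_t;\mathbb C)$, with intersection form $\langle\,,\rangle$ and Hodge norm $\|\cdot\|$. This is a polarized variation of Hodge structure [Sc]. The Hodge summands are orthogonal for the Hodge metric. We have $|\langle u,v\rangle|\le\|u\|\|v\|$, and $\|v\|^2=|\langle v,\bar v\rangle|$ if $v$ has pure type.

Let $\delta_k(t)\in V_t$ be Poincaré dual to $\partial\Delta_k(t)$. The Gysin sequence and the Lefschetz hyperplane theorem show that these flat sections span $V_t$. In particular $\dim V_t\le\mu$.

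The next estimate is standard [Sc, Si]. We prove it to make the constant explicit.

**Lemma 6.1.** Consider a polarized variation of rank at most $\mu$, with Hodge indices in $[0,n]$, on a bounded plane domain. Let $\lambda|dt|$ be the Poincaré metric of curvature $-1$, and put $K=2n^2\mu$.

(a) A nonzero flat section $\delta$ satisfies $\big|d\log\|\delta\|\big|\le K\lambda|dt|$.

(b) For a nonzero holomorphic section $\omega$, the function $\log\|\omega\|+K\log\lambda$ is subharmonic.

*Proof.* Write the flat connection as $\nabla^u+\Theta\,dt+\Theta^*d\bar t$. Here $\nabla^u$ is unitary and preserves the Hodge decomposition, and $\Theta$ lowers the Hodge index by one. Flatness says that $\Theta$ is holomorphic for $\nabla^u$ and that $\nabla^u$ has curvature $-[\Theta,\Theta^*]\,dt\wedge d\bar t$.

A holomorphic section $v$ of a Hermitian bundle with curvature $\mathcal R\,dt\wedge d\bar t$ satisfies
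$$\partial_t\partial_{\bar t}\log\|v\|^2\ge-(\mathcal Rv,v)/\|v\|^2.\tag{5}$$
Apply this to $\Theta$, with the Hilbert–Schmidt norm $|\cdot|$. It gives
$$\partial_t\partial_{\bar t}\log|\Theta|^2\ge|[\Theta,\Theta^*]|^2/|\Theta|^2.$$
Let $N$ multiply each Hodge summand by its index. Then $[N,\Theta]=-\Theta$, so
$$|\Theta|^2=|\operatorname{tr}(N[\Theta,\Theta^*])|\le n\sqrt\mu\,|[\Theta,\Theta^*]|.$$
Hence $\partial_t\partial_{\bar t}\log|\Theta|^2\ge|\Theta|^2/(n^2\mu)$. The Ahlfors–Schwarz lemma gives $|\Theta|^2\le K\lambda^2/4$.

A flat section satisfies $|d\log\|\delta\||\le2|\Theta||dt|$, which proves (a).

The Chern connection of the holomorphic bundle underlying the variation is $\nabla^u-\Theta\,dt+\Theta^*d\bar t$. Its curvature is $-2[\Theta,\Theta^*]\,dt\wedge d\bar t$. By (5),
$$\partial_t\partial_{\bar t}\log\|\omega\|\ge-|\Theta|^2\ge-K\lambda^2/4.$$
Since $\partial_t\partial_{\bar t}\log\lambda=\lambda^2/4$, this proves (b). ∎

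Call a real number $c$ **admissible** if $|c|\le R$ and
$$|c-\operatorname{Re}c_j|\ge\rho\quad\text{for all }c_j\in\Sigma,$$
where $\rho\le1$ is a power of 2 with moderate inverse. For such $c$, continue $\Pi$ from infinity down the ray $c+i[0,\infty)$, using any fixed branch of $z$. Put $r(t)=\operatorname{dist}(t,\Sigma)$.

**Proposition 6.2.** There is a moderate $C$ such that, for every $a$ on this ray and every $t$ with $|t-a|\le r(a)/2$,
$$\|\Pi(t)\|\le C(1+|t|)^n,\qquad\|\Pi(t)^{-1}\|\le C.$$

*Proof.* **Step 1: flat sections near infinity.** On the Fermat fibre, the group generated by the $\gamma_j$ acts by Hodge isometries, and the orbit of $\delta_0$ spans $V$. Each character therefore occurs at most once. So each character component $v$ of $\delta_0$ has pure Hodge type.

Writing $v$ as an average over the group and using Pham's bound gives $\|v\|^2=|\langle v,\bar v\rangle|\le2$. Thus $\|\delta_k\|^2\le2\mu$ on this fibre.

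Apply Lemma 6.1(a) to the projective closures of $\{F_0+g_z=1\}$ over $|z|<2z_0$. It follows that $\|\delta_k(t)\|\le3^K\sqrt{2\mu}$ for $|t|\ge R$, on the branches of Lemma 5.2.

**Step 2: norms from periods.** Choose a basis of $V$ among the $\delta_k$. Its intersection matrix is constant and invertible, with integer entries bounded by 2. By Cramer's rule there is a moderate $C_1$ such that, on every fibre and every branch,
$$\|v\|\le C_1\max_k\|\delta_k\|\cdot\max_k|\langle v,\delta_k\rangle|\qquad(v\in V_t).\tag{6}$$

For $\alpha\in\mathcal B$, the form $x^\alpha dx/(F-t)^n$ has no pole along the hyperplane at infinity, because $|\alpha|+n+1\le nD$. Its residue along $Y_t$ is a single-valued holomorphic section $\omega_\alpha$ of $V$ over $\mathbb C\setminus\Sigma$ [Gr].

Write $\Pi'_{\alpha k}$ as the integral of $x^\alpha dx/(2\pi i(F-t))$ over a tube around $\partial\Delta_k(t)$, and differentiate $n-1$ times. This gives
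$$\Pi^{(n)}_{\alpha k}=\pm(n-1)!\,\langle\omega_\alpha,\delta_k\rangle.\tag{7}$$
On the circle $|t|=8R$, the left side is moderate by Lemma 5.2 and Cauchy's estimate. By Step 1 and (6), $\|\omega_\alpha\|$ is moderate on that circle.

**Step 3: the maximum principle.** Let $\lambda|dt|$ be the Poincaré metric of $\{|t|<16R\}\setminus\Sigma$. Comparison with discs gives
$$\frac1{8R}\le\lambda(t)\le\frac{2}{\min(r(t),8R)}\qquad(|t|\le8R).$$
By Lemma 6.1(b), the function
$$u=\log\|\omega_\alpha\|+K\log\lambda+4K\log|\chi|$$
is subharmonic. (If $\omega_\alpha\equiv0$, the bound (8) below is trivial.)

In a sector at $c_j$, Lemma 6.1(a) gives $\|\delta_k\|=O(|t-c_j|^{-2K})$. Lemma 5.3 and Cauchy's estimate give $\Pi^{(n)}=O(|t-c_j|^{-3n/2})$. By (6) and (7),
$$u(t)\le(K-3n/2)\log|t-c_j|+O(1)\longrightarrow-\infty.$$
No bound on the implied constants is needed here.

The maximum of $u$ on $|t|\le8R$ is therefore attained on the outer circle, where $u\le W^{O(1)}$. Hence, for a moderate $C_2$,
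$$\|\omega_\alpha(t)\|\le C_2|\chi(t)|^{-4K}\qquad(|t|\le8R).\tag{8}$$

**Step 4: conclusion.** If $|a|\ge4R$, the disc $|t-a|\le r(a)/2$ lies in $|t|\ge R$, and Lemma 5.2 applies.

Otherwise the disc lies in $|t|\le8R$. Start at the point of the ray of modulus $4R$, follow the ray to $a$, and go straight to $t$. Along this path $r\ge\rho/2$. Its hyperbolic length is at most
$$3+3\sum_j\int_0^{4R}\frac{dy}{|c+iy-c_j|}=O(\mu\log(R/\rho))=W^{O(1)}.$$
So $\|\delta_k\|$ is moderate on the path by Lemma 6.1(a), and $\|\omega_\alpha\|$ is moderate by (8). By (7), $\Pi^{(n)}$ is moderate there.

The lower derivatives at the starting point are moderate by Lemma 5.2. Integrating $n$ times shows that $\Pi(t)$ is moderate. Finally, (4) and Cramer's rule show that $\Pi(t)^{-1}$ is moderate. ∎

## 7. Computing the conjugation matrix

**Proposition 7.1.** For an admissible rational $c$ of bit size $W^{O(1)}$, computing the integer matrix $\sigma_c$ is fast.

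*Proof.* By (1) and Proposition 6.2, $\|\sigma_c\|\le C_3$ for a moderate $C_3\ge1$. Put $\epsilon=1/(100C_3)$.

*Initial value.* Let $t_0=c+iT$, with $T\ge4R$ a power of 2, and choose $z$ with $z^{-D}=t_0$. By Lemma 5.2,
$$\operatorname{diag}(z^{-|\alpha|-n})\Pi_0=\Pi(t_0)\,\widehat\Pi(z)^{-1}\Pi_0.$$
For a sufficiently large moderate $T$, the factor $\widehat\Pi(z)^{-1}\Pi_0$ is within $\epsilon/2$ of the identity. Approximating the left side to $W^{O(1)}$ bits gives a matrix
$$\widetilde\Pi_*=\Pi(t_0)(1+E_*),\qquad\|E_*\|\le\epsilon.$$

This approximation is fast. The algebraic numbers involved are roots of explicit polynomials. For the Gamma values in (3), whose arguments lie in $\frac1D\mathbb Z\cap(0,n+1]$, use
$$\Gamma(a)=P^a\sum_{j\ge0}\frac{(-P)^j}{j!\,(a+j)}+\int_P^\infty e^{-x}x^{a-1}dx.$$
Take a sufficiently large integer $P=W^{O(1)}$, discard the integral, and keep $O(P)$ terms.

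*Subdivision.* Choose dyadic $y_j$ with $|y_j-\operatorname{Im}c_j|\le\rho$. Take the ordinates $0$, $T$, and all numbers in $[0,T]$ of the form
$$y_j+a\,2^{b-3}\rho,\qquad a,b\in\mathbb Z,\quad|a|\le17,\quad0\le b\le\log_2(2T/\rho).$$
Sorting them downwards gives points $t_0,\dots,t_m=c$ on the ray, with $m=W^{O(1)}$.

We claim that $|t_{l+1}-t_l|\le r(t_l)/4$. Let $c_j$ be a critical value nearest to $t_l$. Take the least $b\ge0$ with $|\operatorname{Im}t_l-y_j|\le2^{b+1}\rho$. Then $r(t_l)\ge2^{b-1}\rho$, while the next ordinate is within $2^{b-3}\rho$. This proves the claim.

*Transport.* The matrix $\Phi(t)=\Pi(t)\Pi(t_l)^{-1}$ is moderate on $|t-t_l|\le r(t_l)/2$, by Proposition 6.2. So its Taylor polynomial of order $J$ approximates $\Phi(t_{l+1})$ within a moderate multiple of $2^{-J}$.

Let $\Phi_j$ and $B_j$ denote Taylor coefficients at $t_l$. Equation (2) gives
$$\Phi_0=1,\qquad(j+1)(t_l-A)\Phi_{j+1}+j\Phi_j=\sum_{k=0}^jB_k\Phi_{j-k}.$$
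For $J=W^{O(1)}$ this is an invertible block triangular system over $\mathbb Q(i)$, so solving it is fast. Doing so for all $l$ in parallel, with $J$ large enough, gives matrices
$$\widetilde\Phi^{(l)}=\Pi(t_{l+1})(1+E_l)\Pi(t_l)^{-1},\qquad\sum_l\|E_l\|\le\epsilon.$$

*Rounding.* The product telescopes:
$$\widetilde\Pi=\widetilde\Phi^{(m-1)}\cdots\widetilde\Phi^{(0)}\widetilde\Pi_*=\Pi(c)(1+E),\qquad\|E\|\le3\epsilon.$$
By (1),
$$\widetilde\Pi^{-1}\,\overline{\widetilde\Pi}=(1+E)^{-1}\sigma_c(1+\overline E).$$
This is within $12\epsilon C_3<1/4$ of $\sigma_c$. Round its entries to the nearest integers. ∎

**Corollary 7.2.** For generic $F$, computing all the jumps $\varepsilon(p)$ is fast.

*Proof.* Consider the gaps between consecutive real critical values, and the interval of length one after the largest. By root separation, for a suitable $\rho$ each interval contains $\mu+1$ dyadic numbers spaced $8\rho$ apart. One of these is at distance at least $4\rho$ from every $\operatorname{Re}c_j$. Approximations of the $c_j$ therefore let us select an admissible $c$ in each interval.

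Propositions 7.1 and 3.1 give $b(M_c)$ for all these $c$ in parallel. Below the least real critical value, $M_c$ is empty. ∎

## 8. From one polynomial to semi-algebraic sets

We use the size bounds of effective quantifier elimination [BPR, Thm. 14.16]:

> **(QE)** Suppose a subset of $\mathbb R^r$ is defined by an existential formula with $k$ quantified variables, using integer polynomials of degree at most $d$ and bit size at most $\tau$. Then it is a Boolean combination of sign conditions on integer polynomials of degree $d^{O(k)}$ and bit size $\tau d^{O(kr)}$.

For $r=1$, every nonzero boundary point of such a set, and its inverse, has absolute value at most $2^{\tau d^{O(k)}}$.

### Bounded basic open sets

**Proposition 8.1.** Let $U=\{Q_1>0,\dots,Q_s>0\}\subset\mathbb R^n$ be bounded, with $n\ge2$. Suppose the $Q_i$ are integer polynomials of degree at most $d$ and bit size at most $\tau$. Then computing all $b_k(U)$ is fast for $W=\tau(sd)^n$.

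*Proof.* Put $G=\prod Q_i$, which can be expanded fast by Kronecker substitution. It is positive on $U$ and zero on $\partial U$.

By (QE), $U$ lies in a ball of moderate radius. Two further applications give powers of two $\eta,\kappa\le1$, with moderate inverses, such that:

- $G$ has no critical value in $(0,3\eta]$;
- $|\nabla G|\ge\kappa$ on the compact set $U\cap\{\eta\le G\le3\eta\}$.

The gradient flow retracts $U$ onto $U\cap\{G\ge2\eta\}$.

Let $D$ be the least even integer greater than $\max(sd,3)$, and take $l$ from Lemma 4.2. Choose a moderate integer $\Lambda$ so large that, for every $0\le m\le2\mu^2$, the function $f=(F_0+ml)/\Lambda$ satisfies $|f|<\eta$ and $|\nabla f|<\kappa$ on $\overline U$. Then use Lemma 4.2 to choose $m$ for which
$$F=F_0-\Lambda G+ml$$
is generic. Put $c^*=-2\eta\Lambda$, so that $F>c^*$ on $\partial U$.

For $0\le u\le1$, the number $-2\eta$ is a regular value of $-G+uf$ on $U$. The corresponding sublevel sets stay in the compact set $U\cap\{G\ge\eta\}$, so they are all diffeomorphic. Hence $U\simeq U\cap M_{c^*}$.

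Lemma 4.3 determines which critical points lie in $U\cap M_{c^*}$, and their indices. Corollary 7.2 gives their jumps. Lemma 3.2 gives the Betti numbers. ∎

### Replacing infinitesimals by rational numbers

Let $Q_a$ be finitely many integer polynomials on $\mathbb R^n$, of degree at most $d$ and bit size at most $\tau$. Assign to each an index $j(a)\in\{1,\dots,r\}$.

For $e\in\mathbb R^r$, form $T(e)$ from the sets $\{Q_a\le e_{j(a)}\}$ by a fixed expression in unions and intersections. Define $T^\circ(e)$ in the same way with strict inequalities. Assume that every $T(e)$ is bounded. Fix a choice of signs and write $e(y)=(\pm y_1,\dots,\pm y_r)$.

**Lemma 8.2.** There is an explicit $y^*\in(0,1)^r$, whose coordinates are powers of two of bit size $\tau d^{O(nr)}$, such that
$$T^\circ(e(y^*))\simeq T(e(y^*))\simeq T(e(y))\qquad\text{for }0<y_1\ll\dots\ll y_r\ll1.$$

*Proof.* Call $e$ *bad* if, for some $x$, the origin lies in the convex hull of
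$$\{\nabla Q_a(x):Q_a(x)=e_{j(a)}\}.$$
By Carathéodory's theorem, the bad set is a finite union of sets, each involving a fixed collection of at most $n+1$ of the $Q_a$ and at most $2n+1$ quantified variables.

Each of these sets has empty interior. Otherwise, semi-algebraic choice would give a $C^1$ witness $x(e)$ on an open set. Differentiating $Q_a(x(e))=e_{j(a)}$ in the direction $\mathbf 1=(1,\dots,1)$ would give a vector having inner product 1 with every gradient in the collection. This contradicts the convex hull condition.

By (QE), the bad set therefore lies in the union of the zero sets of finitely many nonzero integer polynomials of degree at most $J=d^{O(n)}$. Their coefficient 1-norms are less than a power of two $H$ with $\log H=\tau d^{O(nr)}$. Let $\Omega$ be the complement of these zero sets.

Fix $e\in\Omega$, and choose $h>0$ so that all points within sup-distance $2h$ of $e$ lie in $\Omega$. We have $T(e+u\mathbf 1)=\{\phi\le u\}$, where $\phi$ is formed from the functions $Q_a-e_{j(a)}$ by minima and maxima.

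At each point $x$ of the compact set $\{|\phi|\le h\}$, there is a vector $v$ with $dQ_a(v)<-1$ whenever $Q_a(x)-e_{j(a)}=\phi(x)$. This condition persists near $x$ and is convex in $v$. A partition of unity gives a vector field along which $\phi$ decreases at rate at least one. Thus, for $-h\le u<u'\le h$, both $T(e+u'\mathbf 1)$ and $T^\circ(e+u'\mathbf 1)$ deformation retract onto $T(e+u\mathbf 1)$. In particular $T^\circ(e)\simeq T(e)$.

If $\|e'-e\|_\infty\le h/2$, then
$$T(e-h\mathbf 1)\subset T(e'-\tfrac h2\mathbf 1)\subset T(e)\subset T(e'+\tfrac h2\mathbf 1).$$
Both composites of two consecutive inclusions are homotopy equivalences, so all three inclusions are. Hence the homotopy type of $T(e)$ is locally constant on $\Omega$.

Finally, consider the connected region
$$0<y_j\le H^{-1}(y_{j+1}\cdots y_r)^J\qquad(1\le j\le r).$$
There the lexicographically lowest monomial of each of our polynomials dominates the sum of its other terms. So $e(y)\in\Omega$ throughout the region. The region contains all $y$ with $0<y_1\ll\dots\ll y_r\ll1$. It also contains the point $y_j^*=H^{-(J+1)^{r-j}}$. ∎

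### Proofs of the theorems

First replace $S$ by its inverse stereographic image in the unit sphere of $\mathbb R^{n+1}$. Each polynomial $P$ becomes $(1-x_0)^dP(x/(1-x_0))$, and we add the sphere equation and the inequality $1-x_0>0$. This does not affect the claimed bounds. After renaming variables, we may assume that $n\ge2$, that $S$ lies in the unit sphere, and that the sphere equation is among the defining conditions.

**Proof of Theorem 1.** Write each equation as two weak inequalities, so that
$$S=\{P_i\ge0\ (i\in I),\quad P_j>0\ (j\in I')\}.$$
For small $y_2>0$, the set $S$ deformation retracts onto its compact subset where all $P_j\ge y_2$. This follows from Hardt's triviality theorem [BPR, Ch. 9] applied to $\min_{j\in I'}P_j$. For $0<y_1\ll y_2$, that compact subset is in turn a deformation retract of its thickening
$$T=\{-P_i\le y_1\ (i\in I),\quad-P_j\le-y_2\ (j\in I')\}.$$
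Lemma 8.2 with $r=2$ gives a bounded basic open set homotopy equivalent to $S$. It is defined by $O(s)$ polynomials of degree at most $d$ and bit size $\tau d^{O(n)}$. Apply Proposition 8.1. The whole computation is fast for $W=\tau(sd)^n$, which gives both bounds. ∎

**Proof of Theorem 2.** Put $m=\min(s,n)$. The number of realizable sign vectors of $P_1,\dots,P_s$ is at most $3^s$ and at most $O(sd)^n$ [BPR, Ch. 7]. Hence it is $O(sd)^m$.

List these vectors by adding one polynomial at a time and testing nonemptiness with Theorem 1. Keep those that satisfy the formula for $S$. If none remains, $S$ is empty.

*A compact model.* For each retained sign vector, replace the conditions
$$P=0,\quad P>0,\quad P<0\qquad\text{by}\qquad|P|\le\epsilon,\quad P\ge\delta,\quad P\le-\delta,$$
respectively. Let $S_{\delta,\epsilon}$ be the union of the resulting sets. Gabrielov and Vorobjov [GV, Lemma 1.9 and Theorem 1.10] prove that, for
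$$0<\epsilon_0\ll\delta_0\ll\dots\ll\epsilon_{\ell+1}\ll\delta_{\ell+1}\ll1,$$
the compact set $T=\bigcup_{j=0}^{\ell+1}S_{\delta_j,\epsilon_j}$ has the same homology as $S$ in degrees at most $\ell$. By Lemma 8.2 we may give these parameters rational values of bit size $\tau d^{O((\ell+1)n)}$.

*A single conjunction.* We use a fibred join, as in [BZ]. The set $T$ is a union of at most $q^m$ compact pieces, for some $q=O((\ell+1)sd)$. Index them as $T_u$ with $u\in\{1,\dots,q\}^m$, allowing repetitions.

Each $T_u$ is defined by $2s$ inequalities
$$a_h(u)P_{\lceil h/2\rceil}(x)+a'_h(u)\ge0\qquad(1\le h\le2s)$$
with rational coefficients. Extend $a_h$ and $a'_h$ by Lagrange interpolation to polynomials in $u$ of degree at most $mq$.

Introduce variables $w_j\in\mathbb R$ and $u_j\in\mathbb R^m$ for $0\le j\le\ell+1$. Define $Z$ by the following conditions, for all $j,k,h$:
$$w_j\ge0,\qquad\sum_jw_j=1,\qquad1\le u_{jk}\le q,\qquad w_j\prod_{a=1}^q(u_{jk}-a)=0,$$
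$$w_j\big(a_h(u_j)P_{\lceil h/2\rceil}(x)+a'_h(u_j)\big)\ge0.$$
Thus, whenever $w_j>0$, the point $u_j$ lies in the grid and $x\in T_{u_j}$. The set $Z$ is compact and projects onto $T$.

The fibre over $x\in T$ maps onto the join of $\ell+2$ copies of the nonempty finite set $\{u:x\in T_u\}$. This map forgets the $u_j$ with $w_j=0$, so its fibres are cubes. The join is $\ell$-connected. Applying the Vietoris–Begle theorem to this map, and then to $Z\to T$, gives
$$b_k(Z)=b_k(T)=b_k(S)\qquad(k\le\ell).$$

The set $Z$ is defined by a conjunction in $O((\ell+1)n)$ variables. The number and degrees of its polynomials are $((\ell+1)sd)^{O(1)}$. Given the list of sign vectors, constructing $Z$ is fast for
$$W=\tau\big((\ell+1)sd\big)^{(\ell+1)n}.$$
Theorem 1 applied to $Z$ gives the stated time bound. The two special cases are $\ell=n$ and $\ell=0$. ∎

**Proof of Theorem 3.** Produce the list of sign vectors by testing all $3^s$ candidates in turn, using the space bound of Theorem 1. This takes polynomial work space.

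For $\ell=n$, the rest of the preceding algorithm is fast for a parameter $W$ whose logarithm is polynomial in the input length. It therefore runs in polynomial space, with bits of the list recomputed whenever they are needed.

Computing $b_0$ is FPSPACE-hard [BC]. For $k\ge1$, the Künneth formula gives
$$b_0(S)=b_k(S\times\mathbb S^k)-b_k(S),$$
where $\mathbb S^k$ is the $k$-sphere. So computing $b_k$ is FPSPACE-hard as well. ∎
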